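\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ga}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\vep}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Almost closed leaves and stable vector bundles]{Almost closed leaves, isomonodromy and stable vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

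\begin{abstract}
We prove that a volume preserving $C^{1}$ action of the fundamental group of a compact hyperbolic surface on a closed manifold is a uniform limit of actions on finite sets, provided that its derivatives grow with an exponent less than $1/2$ in the hyperbolic distance. The exponent $1/2$ is optimal: at this value the Riemann bilinear relations produce a counterexample. We deduce that every stable bundle of degree $0$ becomes arbitrarily close to the trivial bundle on a finite unramified covering, which gives the Ehrenpreis conjecture for bundles. The theorem also applies to the isomonodromy foliation of every compact family of curves. Consequently, for coprime rank and degree, the Narasimhan-Seshadri connection of any stable bundle on one fiber extends, after an unramified base change, to a $\mathrm{PU}(n)$-connection of arbitrarily small curvature.
\end{abstract}
\maketitle
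\tableofcontents

\section{Introduction}
The Narasimhan-Seshadri theorem \cite{NS} does for vector bundles what uniformization does for Riemann surfaces, and much of Teichm\"uller theory has a counterpart for moduli of bundles. This dictionary is the subject of Takhtajan's paper \cite{Tak}. The Beltrami equation corresponds to the equation $\bar\partial f=f\mu$, and the Weil-Petersson form to the Narasimhan-Atiyah-Bott form. By the Riemann bilinear relations, both forms are multiples of the Goldman form \cite{Gol}.

These statements concern a surface of fixed genus. A central fact about the tower of its coverings is the Ehrenpreis conjecture, proved by Kahn and Markovi\'c \cite{KM2}: any two compact Riemann surfaces of genus greater than one have finite unramified coverings that are almost conformally equivalent. What happens to stable bundles in this tower? Does a stable bundle of degree $0$ become almost trivial? Does a stable bundle on one fiber of a compact family of curves extend to an almost flat bundle after an unramified base change? Without the word `almost', the first property requires finite monodromy, and the second requires a compact leaf of the isomonodromy foliation.

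Both questions are cases of a single one. Let $X=\Ga\backslash\HH$ be a compact hyperbolic surface, and let $\Ga$ act on a closed manifold $M$. Does the flat bundle over $X$ with fiber $M$ have almost horizontal sections over finite unramified coverings of $X$? Equivalently, is the action a uniform limit of actions on finite sets? An invariant probability measure is necessary. Our main result, Theorem \ref{main}, says that the answer is positive for every volume preserving $C^{1}$ action such that
\begin{equation}\label{kappa}
\|D\g\|_{\infty}\le Ce^{\kappa\, d(z_{0},\g z_{0})},\quad\g\in\Ga,\qquad\text{with}\quad\kappa<\tfrac12,
\end{equation}
and that the sections can be chosen equidistributed. No ergodicity, homogeneity or cohomological assumption is made. Theorem \ref{sharp} gives a real-analytic counterexample with $\kappa=1/2$.

The same constant $1/2$ occurs in the Schwarz lemma for the Teichm\"uller space. For this reason \eqref{kappa} holds for the monodromy action of any compact holomorphic family of curves on a smooth compact moduli space of stable bundles. That action preserves the Goldman form, and hence a volume. Thus the second question has a positive answer for coprime rank and degree (Theorem \ref{iso}). So does the first one (Theorem \ref{bundles}).

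For a single transformation, approximation by permutations goes back to Lax \cite{Lax}. For free groups it was established by Bowen \cite{Bow} and by Kerr and Nowak \cite{KN}, who call such actions residually finite. Bowen showed that his symbolic theorem fails for surface groups, and asked whether its consequence for homogeneous spaces survives. For surface groups, approximation outside a set of small measure is always possible \cite{BT}, and there is a similar result for unitary representations \cite{LS}. Neither gives uniform bounds. The earlier uniform results in the literature concern particular homogeneous actions and rest on exponential mixing; see \cite{KM1,KM2,KLM,Rao}.

Our proof borrows several ideas. Finite coverings are obtained from rational solutions of linear equations, as in \cite{Bow,Cal}. Pieces are glued along closed curves after an imbalance has been corrected, as in \cite{KM1,KM2}. The correction follows the absorbing method of combinatorics \cite{RRS}. The new ingredient is a Gaussian approximate solution of the gluing equations. Its covariance comes from flows of finite energy on a tree (cf.\ \cite{Ly}), which is where the exponent $1/2$ enters. Its symmetry allows all errors to be corrected locally in $M$.

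The paper is organized as follows. In \S\,\ref{models} we state a growth condition weaker than \eqref{kappa} and derive from it a ribbon graph carrying Gaussian vectors. In \S\,\ref{systems} we reduce the problem to finding a nonnegative solution of linear equations. In \S\,\ref{positive} we construct two families of signed solutions and combine them to prove the main theorem. The counterexample is given in \S\,\ref{critical}, and the applications to stable bundles in \S\,\ref{stable}.

\section{Flat bundles and finite models}\label{models}
\subsection{Finite models}
Let $X=\Ga\backslash\HH$ be a compact Riemann surface of genus greater than one, with the metric of curvature $-1$. Fix $z_{0}\in\HH$ and a finite set of generators of $\Ga$, and put $\ell(\g)=d(z_{0},\g z_{0})$. Let $\Ga$ act by $C^{1}$ diffeomorphisms on a closed connected manifold $M$ of dimension $m\geq1$, preserving a smooth positive measure. We choose a Riemannian metric having this measure as its volume. The letters $c,C$ denote positive constants, which may change from line to line.

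A \emph{finite $\vep$-model} of the action is a nonempty finite $\Ga$-set $S$ with a map $f:S\to M$ such that
$$d(f(\g s),\g f(s))\le\vep\quad\text{for all $s\in S$ and all generators $\g$}.$$
Its \emph{distribution} is the image under $f$ of the uniform probability measure on $S$.

Let $\cM=\Ga\backslash(\HH\times M)$ be the associated flat bundle over $X$. Its sections over the covering $\Ga\backslash(\HH\times S)$ are the equivariant maps $F:\HH\times S\to M$. We call $F$ \emph{$\vep$-horizontal} if $|dF|\le\vep$ over a fixed compact fundamental domain of $\Ga$.

\begin{lemma}\label{section}
If the action is smooth and $\vep$ is small, every finite $\vep$-model gives a smooth $C\vep$-horizontal section with $F(z_{0},s)=f(s)$. The constant $C$ does not depend on the model.
\end{lemma}
\begin{proof}
Choose an embedding $j:\cM\to\RR^{N}$ and a smooth compactly supported function $\chi\geq0$ on $\HH$ with $\chi(z_{0})=1$ and $\sum_{\g}\chi(\g^{-1}z)=1$. The map
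$$(z,s)\mapsto\sum_{\g\in\Ga}\chi(\g^{-1}z)\,j[z,\g f(\g^{-1}s)]$$
is $\Ga$-invariant. Over the fundamental domain it is $O(\vep)$-close in $C^{1}$ to $j[z,f(s)]$. Project it to the nearest point of the fiber over $z$.
\end{proof}

\subsection{The growth condition}
Put $L(\g)=\max(\|D\g\|_{\infty},\|D\g^{-1}\|_{\infty})$. This function is submultiplicative, and $L(\g^{-1})=L(\g)\geq1$. Until the end of \S\,\ref{positive} we assume that
\begin{equation}\label{growth}
\limsup_{R\to\infty}\frac1R\log\sum_{\ell(\g)\le R}L(\g)^{-2}>0.
\end{equation}
There are at least $ce^{R}$ elements with $\ell(\g)\le R$, so \eqref{kappa} implies \eqref{growth}. Condition \eqref{growth} depends neither on the metric of $M$ nor on that of $X$. It holds for all isometric actions, and also for all non-faithful actions, since the kernel then contains a free group of rank two.

Fix a non-separating simple closed curve on $X$, and let $\nu:\Ga\to\ZZ$ be the intersection number with it. The next lemma is an argument of the type used in \cite{BJ}.

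\begin{lemma}\label{semigroup}
There is a finite set $A\subset\ker\nu$ with $\sum_{\g\in A}L(\g)^{-2}\geq2$ such that distinct positive words of equal length in $A$ represent distinct elements of $\Ga$.
\end{lemma}
\begin{proof}
Use the disk model with $z_{0}=0$, and let $\g^{\pm}\in S^{1}$ be the radial projections of $\g^{\pm1}z_{0}$. The normal subgroup $\ker\nu$ has no fixed point on $S^{1}$. So $S^{1}$ is covered by finitely many closed arcs $I'$, each lying in the interior of a closed arc $I$ such that $t_{I}I\cap I=\emptyset$ for some $t_{I}\in\ker\nu$. The formula for the derivative of a M\"obius transformation gives a constant $C_{0}$ with the following property: if $\g^{-}\in I$, then $\g t_{I}I$ lies within $C_{0}e^{-\ell(\g)}$ of $\g^{+}$.

By \eqref{growth}, there are $\beta>0$ and arbitrarily large $R$ such that the sum of $L(\g)^{-2}$ over the shell $R\le\ell(\g)<R+1$ is at least $e^{\beta R}$. On this shell $\nu$ takes $O(R)$ values. By discreteness, an arc of length $O(e^{-R})$ contains $\g^{+}$ or $\g^{-}$ for only boundedly many $\g$ in the shell. Hence the shell contains a set $A_{0}$ with
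$$\sum_{\g\in A_{0}}L(\g)^{-2}\geq cR^{-1}e^{\beta R},$$
on which $\nu$ is constant, and for which the points $\g^{+}$ lie in one arc $I'_{+}$, the points $\g^{-}$ lie in one arc $I'_{-}$, and each of these two families is $3C_{0}e^{-R}$-separated.

Put $t_{\pm}=t_{I_{\pm}}$. For large $R$ the sets $\g^{-1}t_{+}I_{+}$, $\g\in A_{0}$, are disjoint subsets of $I_{-}$, and the sets $\g t_{-}I_{-}$ are disjoint subsets of $I_{+}$. So the elements $\g_{1}t_{-}\g_{2}^{-1}t_{+}\in\ker\nu$, where $\g_{1},\g_{2}\in A_{0}$, map $I_{+}$ onto pairwise disjoint subsets of $I_{+}$. The sum of $L^{-2}$ over them is at least $cR^{-2}e^{2\beta R}$, and we take them for $A$.
\end{proof}

\subsection{The ribbon graph}\label{graph}
The infinite cyclic covering defined by $\nu$ is a chain of copies of $X$ cut along the curve. Let $X_{1}$ be a finite subchain containing loops that represent the elements of $A$. It has two boundary circles, and by gluing them we get a finite cyclic covering $Y_{0}\to X$. Choose a trivalent graph $\cG$ of which $X_{1}$ is a regular neighborhood. Every vertex of $\cG$ has three \emph{corners}, and every edge has two \emph{sides}. The reverse of an oriented edge $e$ is denoted by $\bar e$.

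By lifting the vertices to $\HH$ we identify the fibers over them with $M$. Parallel transport along a path $w$ between two vertices is then an element $\phi_{w}\in\Ga$. Put $L_{0}=\max_{e}L(\phi_{e})$. A path in $\cG$ is \emph{reduced} if it does not backtrack.

\begin{lemma}\label{paths}
For every $0<\theta<1$ and every oriented edge $e$ there are distinct reduced paths $w$ of a common length at least $2$, starting with $e$, and numbers $t_{w}>0$ such that
$$\sum_{w}t_{w}=1\quad\text{and}\quad\sum_{w}t_{w}^{2}L(\phi_{w})^{2}\le\theta.$$
\end{lemma}
\begin{proof}
The words of length $k$ in $A$ give distinct reduced closed paths of length $O(k)$ with $\sum L(\phi_{w})^{-2}\geq c2^{k}$. Losing a factor $O(k)$, we keep only the paths with a given length and a given first edge. Any two oriented edges of a finite connected trivalent graph are joined by a reduced path, so after adding a common initial segment of bounded length all the paths start with $e$. For large $k$ we get $W=\sum L(\phi_{w})^{-2}\geq1/\theta$, and we put $t_{w}=L(\phi_{w})^{-2}/W$.
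\end{proof}

A pair of random vectors $(\eta,\eta')$ is \emph{exchangeable} if it has the same law as $(\eta',\eta)$.

\begin{lemma}\label{gauss}
There are continuous fields $\Sigma_{e}$ of symmetric bilinear forms on $T^{*}M$, with $(\phi_{e})_{*}\Sigma_{e}=\Sigma_{\bar e}$, that have the following property. For each vertex $v$ and each $x\in M$ there is a nondegenerate centered Gaussian vector $(\eta_{1},\eta_{2},\eta_{3})\in(T_{x}M)^{3}$, indexed by the corners at $v$, with law continuous in $x$, such that
\begin{itemize}
\item[(i)] each pair $(\eta_{i},\eta_{j})$ is exchangeable;
\item[(ii)] $\eta_{i}-\eta_{j}$ has covariance $\Sigma_{e}(x)$, where $e$ leaves $v$ between the corners $i$ and $j$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma \ref{paths} to all oriented edges with $\theta=1/(2L_{0}^{2})$. Starting with $e$, choose a path $w$ with probability $t_{w}$, then do the same starting with the last edge of $w$, and so on. Lift this random ray to the universal covering tree, rooted over the origin of $e$. For an edge $a$ of the tree directed away from the root, let $\vartheta_{e}(a)$ be the probability that the ray passes through $a$, and put $\vartheta_{e}(\bar a)=-\vartheta_{e}(a)$. Let $\phi^{a}$ be the transport from the root to the origin of $a$. The sum of $\vartheta_{e}(a)^{2}L(\phi^{a})^{2}$ over the edges that can occur last after $k$ steps is at most $2^{-k}$. Each step involves boundedly many edges, so
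\begin{equation}\label{energy}
\sum_{a}\vartheta_{e}(a)^{2}L(\phi^{a})^{2}<\infty.
\end{equation}

To a corner of $\cG$ lying between outgoing edges $e'$ and $e''$ assign the flow $\vartheta=\vartheta_{e'}-\vartheta_{e''}$. Its three outgoing values at any vertex of the tree sum to zero. Let $\mathsf{g}$ be the metric on $T^{*}M$, and put
$$\Sigma_{e}=\sum_{\vartheta}\ \sum_{a\text{ over }e}\vartheta(a)^{2}\,(\phi^{a})_{*}\mathsf{g},$$
where $\vartheta$ runs over the flows of all corners. The series converges uniformly by \eqref{energy}, and $(\phi_{e})_{*}\Sigma_{e}=\Sigma_{\bar e}$.

At a vertex $v$ write $\Sigma_{ij}$ for the form of the edge between the corners $i$ and $j$, and put $\Sigma_{ii}=0$. The values of a flow at a vertex over $v$ are the differences $s_{i}-s_{j}$ of three numbers. For any inner product, if $\xi_{1}+\xi_{2}+\xi_{3}=0$, then
$$-\sum_{i<j}(s_{i}-s_{j})^{2}\langle\xi_{i},\xi_{j}\rangle=\Big|\sum_{i}s_{i}\xi_{i}\Big|^{2}.$$
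Keeping only the terms that come from the roots of the three flows of the corners at $v$, we get $-\sum_{i<j}\Sigma_{ij}(\xi_{i},\xi_{j})\geq\sum_{i}|\xi_{i}|^{2}$ on this subspace. By compactness, for large $\lambda$ the form $\lambda|\sum\xi_{i}|^{2}-\sum_{i<j}\Sigma_{ij}(\xi_{i},\xi_{j})$ is positive definite on $(T^{*}_{x}M)^{3}$ for all $x$. It is the covariance of a Gaussian vector, with blocks $\lambda\mathsf{g}-\frac12\Sigma_{ij}$. All blocks are symmetric and the diagonal ones coincide, which gives (i). Property (ii) is immediate.
\end{proof}

\section{Balanced systems}\label{systems}
\subsection{Shuffles}
Sets of measure zero are ignored throughout. A \emph{$\delta$-shuffle} is a measure preserving bijection of $M$ that preserves each cell of some finite partition into sets of diameter at most $\delta$. Its conjugate by $\g\in\Ga$ is an $L(\g)\delta$-shuffle. We need the following form of Lax's theorem.

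\begin{lemma}\label{lax}
For every $\phi\in\Ga$ and $\delta>0$ there is a $\delta$-shuffle $\alpha$ such that $\phi\alpha$ permutes the cells of a finite partition $\cQ$ of $M$ into sets of diameter at most $\delta$.
\end{lemma}
\begin{proof}
Take any finite partition $\{P_{i}\}$ with diameters at most $\delta$. The $i$-th row and the $i$-th column of the matrix $\vol(\phi P_{i}\cap P_{j})$ have the same sum, so the matrix is a combination of simple cycles $Z$ with coefficients $t_{Z}>0$. Split $\phi P_{i}\cap P_{j}$ into sets $Q_{j,Z}$ of measure $t_{Z}$, one for each cycle containing the step $i\to j$. Then $P_{i}$ is partitioned by the sets $Q_{i,Z}$ and also by the sets $\phi^{-1}Q_{j,Z}$, where $Z$ passes through $i$ and $j$ follows $i$ in $Z$. Let $\alpha$ map $Q_{i,Z}$ onto $\phi^{-1}Q_{j,Z}$, preserving the measure.
\end{proof}

\subsection{The gluing equations}
The complement $Y_{0}\setminus\cG$ is an annulus. Its two ends give closed edge paths $w_{+}$ and $w_{-}$, which together pass once along every side and once through every corner. Orient them in parallel, and let them start at corners $o_{+}$ and $o_{-}$ joined by an arc $\sigma$ across the annulus. Then $Y_{0}$ is obtained from $\cG\cup\sigma$ by attaching one disk along $w_{+}\sigma w_{-}^{-1}\sigma^{-1}$, so that $\phi_{\sigma}\phi_{w_{+}}=\phi_{w_{-}}\phi_{\sigma}$.

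Given a $\delta$-shuffle $\alpha$, we define \emph{side maps}. A side that is traversed by $w_{\pm}$ along the oriented edge $e$ carries the map $\phi_{e}$, with two exceptions: the first side of $w_{+}$ carries $\phi_{e}\alpha$, and the first side of $w_{-}$ carries $\phi_{e}\phi_{\sigma}\alpha\phi_{\sigma}^{-1}$. In the opposite direction a side carries the inverse map. The products of the side maps along $w_{+}$ and $w_{-}$ are $T=\phi_{w_{+}}\alpha$ and $\phi_{\sigma}T\phi_{\sigma}^{-1}$. The two sides of an oriented edge $e$ join the two corners adjacent to $e$ at its origin to the two corners adjacent to it at its end. The pair of their side maps is a measure preserving map $\Psi_{e}:M^{2}\to M^{2}$.

The \emph{marginals} of a function on $M^{k}$ are its integrals over some of the variables. We say that the function has \emph{width} at most $r$ if it vanishes on tuples of diameter greater than $r$. Let $\one_{r}$ be the indicator function of the triples of diameter at most $r$.

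A \emph{system} is a family $\mu=(\mu_{v})$ of bounded measurable real functions on $M^{3}$, with variables indexed by the corners at the vertices $v$, all of whose one-variable marginals are equal to one and the same constant. For an edge $e$ leaving $v$, let $\mu_{e}$ be the marginal of $\mu_{v}$ in the two corners adjacent to $e$. The \emph{defect} of $\m{}u$ at $e$ is
$$\mu_{e}-\mu_{\bar e}\circ\Psi_{e}.$$
Both its marginals vanish. A system is \emph{balanced} if all its defects are zero. For a given $\alpha$ the balanced systems form a vector space.

\begin{proposition}\label{gluing}
Let $\alpha$ be given by Lemma \ref{lax} for $\phi=\phi_{w_{+}}$. If there is a nonzero nonnegative balanced system of width at most $r$, then the action has a finite $C(r+\delta)$-model whose distribution is within Kantorovich distance $C\delta$ of the normalized volume. The constant $C$ does not depend on $r$ and $\delta$.
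\end{proposition}
\begin{proof}
Place the partition $\cQ$ at $o_{+}$ and the partition $\phi_{\sigma}\cQ$ at $o_{-}$, and carry them to all other corners by the side maps. Since $T$ permutes $\cQ$, every side map sends cells to cells. All cells have diameter $O(\delta)$.

Consider the integrals of the $\mu_{v}$ over products of three cells. These nonnegative numbers satisfy homogeneous linear equations with integer coefficients: the edge equations, and the equality of the masses of $Q$ at $o_{+}$ and $\phi_{\sigma}Q$ at $o_{-}$ for each $Q\in\cQ$. So there is a rational solution with the same support, as close to them as we wish. Clear denominators and take, for each vertex and each triple of cells, the resulting number of copies of the vertex, labeled by this triple. By the edge equations the copies can be joined into a finite covering of $\cG$ in which the labels follow the side maps.

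Let $S_{\pm}$ be the sets of lifts of $o_{\pm}$. The paths $w_{\pm}$ permute them, and the labels give maps $S_{\pm}\to\cQ$ that intertwine these permutations with $T$. The two maps have fibers of equal size over each cell. Let $N$ be a common multiple of the orders of the two permutations. Intersection with an arc joining the boundary circles of $X_{1}$ gives a homomorphism $\pi_{1}(X_{1})\to\ZZ/N$ equal to $1$ on both $w_{\pm}$. Replace our covering by its fiber product with the corresponding cyclic covering.

Now all orbits in $S_{\pm}$ have length $N$. An orbit over a $T$-cycle of length $k$ has $N/k$ points over each cell of the cycle. Therefore $S_{+}$ and $S_{-}$ have equally many orbits over each cycle, and there is an equivariant bijection $S_{+}\to S_{-}$ over $\cQ$. We use it to lift $\sigma$. By equivariance the attaching path of the disk lifts to closed paths, and we get a finite unramified covering $Y\to Y_{0}$.

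To each vertex of $Y$ assign a point of one of its three cells, using the cell at $o_{+}$ where there is one. The three cells are within $r+O(\delta)$ of each other. So along every lifted edge of $\cG\cup\sigma$ the assigned points agree with parallel transport up to $O(r+\delta)$. Let $S$ be the fiber of $Y\to X$ over the base point. Join the vertex of $o_{+}$ by fixed paths to the preimages of the base point in $Y_{0}$, and define $f:S\to M$ by transport along their lifts. A generator of $\Ga$ then corresponds to edge paths of bounded length, so $f$ is an $O(r+\delta)$-model. The cells at $o_{+}$ occur with frequencies arbitrarily close to their normalized volumes, and transport preserves the volume. This proves the statement about the distribution.
\end{proof}

\subsection{Fillings}
A \emph{filling} of a function $q(x,y)$ is a bounded function $\tau(x,y,z)$ such that
$$\int\tau\,dz=q,\qquad\int\tau\,dx=0,\qquad\int\tau\,dy=0.$$
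Choose one orientation of each edge. If we subtract from a system, at the origin of each edge, a filling of the corresponding defect, we obtain a balanced system.

For small $r$ choose a continuous partition of unity $\{\chi_{i}\}$ subordinate to balls $B(x_{i},r/2)$, with multiplicity at most $C$ and with $\int\chi_{i}\geq cr^{m}$, where the constants depend only on $M$. Put $u_{i}=\chi_{i}/\int\chi_{i}$. For a continuous function $h$ on $M$ define
$$T^{k}_{r}h(y_{1},\dots,y_{k})=\sum_{i}\Big(\int\chi_{i}\Big)u_{i}(y_{1})\cdots u_{i}(y_{k})\Big(\sum_{j=1}^{k}h(y_{j})-(k-1)\int hu_{i}\Big).$$
This function is continuous and symmetric, has width at most $r$, and is bounded by $C_{k}r^{-m(k-1)}\|h\|_{\infty}$. Integration over one variable gives $T^{k-1}_{r}h$, and $T^{1}_{r}h=h$.

\begin{lemma}\label{filling}
Let $r$ be small, and let $q$ be a continuous function on $M^{2}$ of width at most $r$.
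\begin{itemize}
\item[(i)] If $q$ is symmetric and has zero marginals, then it has a filling of width at most $5r$, bounded by $Cr^{-m}\|q\|_{\infty}$, where $C$ depends only on $M$.
\item[(ii)] Let $q$ have constant marginals, and let $\beta,\beta'$ be products of at most $k$ $\delta$-shuffles. For small $\delta$, the function $q\circ(\beta\times\beta')-q$ has a filling of width at most $5r$. For fixed $q$ and $k$, its sup norm tends to zero with $\delta$, uniformly in $\beta,\beta'$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The function $q_{i}=\frac12(\chi_{i}(x)+\chi_{i}(y))q$ is symmetric, so its two marginals are the same function $h_{i}$. We have $|h_{i}|\le Cr^{m}\|q\|_{\infty}$ and $\sum h_{i}=0$. The functions $q_{i}'=q_{i}-T^{2}_{r}h_{i}$ have zero marginals, are supported in $B(x_{i},5r/2)^{2}$, are bounded by $C\|q\|_{\infty}$, and sum to $q$. Take $\tau=\sum_{i}q_{i}'(x,y)u_{i}(z)$.

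(ii) Apply the shuffles one at a time. It is enough to fill $q'(\alpha x,y)-q'(x,y)$, and the analogous expression in $y$, where $\alpha$ is a $\delta$-shuffle and $q'$ is $q$ composed with the preceding shuffles. Call this difference $q''$. It has width at most $2r$, and it tends to zero uniformly with $\delta$, because $q$ is uniformly continuous. Since $q'$ has constant marginals, $\int q''dy=0$. Moreover, $\int_{P}q''dx=0$ for each cell $P$ of the partition preserved by $\alpha$. For $x\in P$ put $\tau=q''(x,y)u_{P}(z)$, where $u_{P}$ is the uniform probability density on a ball of radius $r$ centered in $P$.
\end{proof}

\section{Nonnegative solutions}\label{positive}
\subsection{Rescaling}
Let $p(x;\eta_{1},\dots,\eta_{k})$ be a continuous compactly supported function on $TM^{\oplus k}$ that is a probability density in each fiber. For small $r$ let $p_{r}$ be the density on $M^{k}$ of the image of $p\,dx\,d\eta$ under the map $(x,\eta)\mapsto(\exp_{x}r\eta_{1},\dots,\exp_{x}r\eta_{k})$. Explicitly,
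$$p_{r}(y_{1},\dots,y_{k})=r^{-mk}\int_{M}p(x;r^{-1}\exp_{x}^{-1}y_{1},\dots,r^{-1}\exp_{x}^{-1}y_{k})\prod_{i}J(x,y_{i})\,dx,$$
where $J$ is smooth near the diagonal and $J(x,x)=1$. So $p_{r}$ is continuous and has width $O(r)$. Substituting $x=\exp_{y}(-r\eta)$, we find that as $r\to0$
\begin{equation}\label{limit}
\begin{split}
r^{m(k-1)}&p_{r}(y,\exp_{y}r\xi_{2},\dots,\exp_{y}r\xi_{k})\\
&\longrightarrow\int_{T_{y}M}p(y;\eta,\eta+\xi_{2},\dots,\eta+\xi_{k})\,d\eta,
\end{split}
\end{equation}
uniformly for $y\in M$ and bounded $\xi_{i}$. The construction commutes with taking marginals.

Suppose that all pairs $(\eta_{i},\eta_{j})$ are exchangeable. Then the two-variable marginals of $p_{r}$ are exactly symmetric. Its one-variable marginals are all equal to a function $h_{r}$, which tends to $1$ uniformly by \eqref{limit}. Thus, for a fixed $b>0$, the continuous function
\begin{equation}\label{corrected}
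\hat p_{r}=p_{r}+T^{k}_{br}(1-h_{r})
\end{equation}
has symmetric two-variable marginals, and its one-variable marginals equal $1$.

In the next two propositions, `for small $\delta$' means for all $\delta$-shuffles $\alpha$, once $\delta$ is below a bound depending on the previously chosen parameters.

\subsection{The Gaussian system}
\begin{proposition}\label{first}
There are constants $c_{1},C_{1}>0$ with the following property. For every $R\geq2$, all sufficiently small $r$ (depending on $R$), and small $\delta$, there is a balanced system $H$ of width at most $C_{1}Rr$ such that for all $v$
$$H_{v}\geq\one_{r}-C_{1}e^{-c_{1}R^{2}}\one_{C_{1}Rr}.$$
\end{proposition}
\begin{proof}
In this proof the constants do not depend on $R$, and $o(1)$ refers to $r\to0$ with $R$ fixed. Let $\jmath_{R}$ be the radial map of $T_{x}M$ that is the identity for $|\eta|\le R$ and satisfies $|\jmath_{R}\eta|=2R-R^{2}/|\eta|$ otherwise. It is a $C^{1}$ diffeomorphism onto the ball of radius $2R$, with Jacobian at least $(1+|\eta|)^{-m-1}$. For a vertex $v$, let $p$ be the joint density of the vectors $\jmath_{R}\eta_{i}$, where the $\eta_{i}$ are given by Lemma \ref{gauss}. It is continuous and compactly supported, and its pairs are exchangeable. It equals the Gaussian density where all $|\eta_{i}|\le R$, and is at most $Ce^{-cR^{2}}$ elsewhere.

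Put $\mu_{v}=\hat p_{r}$ with $b=1$. This is a system of width at most $4Rr$. By \eqref{limit}, for small $r$ we have $\mu_{v}\geq cr^{-2m}\one_{r}$. Let $\mathrm{N}_{\Sigma}$ denote the Gaussian density with covariance $\Sigma$. Again by \eqref{limit},
$$r^{m}\mu_{e}(y,\exp_{y}r\xi)=\mathrm{N}_{\Sigma_{e}(y)}(\xi)+O(e^{-cR^{2}})+o(1)$$
uniformly for bounded $\xi$. For $\phi=\phi_{e}$ we have
$$\phi(\exp_{y}r\xi)=\exp_{\phi y}r(D\phi\,\xi+o(1))\quad\text{and}\quad\mathrm{N}_{\Sigma_{\bar e}(\phi y)}(D\phi\,\xi)=\mathrm{N}_{\Sigma_{e}(y)}(\xi),$$
since $\phi$ is of class $C^{1}$, preserves the volume, and sends $\Sigma_{e}$ to $\Sigma_{\bar e}$. Hence for small $r$ the function $\mu_{e}-\mu_{\bar e}\circ(\phi\times\phi)$ is bounded by $Cr^{-m}e^{-cR^{2}}$. It is continuous and symmetric, has zero marginals, and has width at most $4L_{0}Rr$. By Lemma \ref{filling}(i) it has a filling of width at most $20L_{0}Rr$, bounded by $Cr^{-2m}e^{-cR^{2}}$.

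The map $\Psi_{e}$ differs from $\phi\times\phi$ by $O(\delta)$-shuffles. By Lemma \ref{filling}(ii), for small $\delta$ the actual defect has a filling with bounds of the same form. Subtract these fillings and divide by $cr^{-2m}$.
\end{proof}

\subsection{The tree system}
The negative part of $H$ is very small, but it extends beyond the region where $H$ is known to be positive. The next system moves it toward the diagonal.

\begin{proposition}\label{second}
There is a constant $C_{2}>1$ with the following property. For all sufficiently small $r$ and small $\delta$ there is a balanced system $G^{r}$ of width at most $C_{2}r$ such that for all $v$
$$G^{r}_{v}\geq\one_{r}-C_{2}\one_{r/2}.$$
\end{proposition}
\begin{proof}
\emph{Step 1: the trees.} Choose $\theta$ with $4L_{0}\sqrt{m\theta}\le1/20$. Given a vertex $v$, apply Lemma \ref{paths} to the three edges leaving $v$, and lift all the paths to the universal covering tree from one root over $v$. Let $\cT$ be the finite subtree spanned by the origins of their edges. We call the oriented edges leaving $\cT$ its \emph{exits}. The last edges of the paths are distinct exits. The boundary of a regular neighborhood of $\cT$ is a circle, which the exits cut into arcs, called \emph{strands}. Each corner of $\cT$ lies on one strand, and the three corners at a vertex lie on different strands.

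Let $L_{1}\geq L_{0}$ bound $L$ for the transports from the root to all vertices of $\cT$ and to the ends of all exits, for every $v$. Fix $b>0$ with $4bL_{1}\le1/20$.

\emph{Step 2: random vectors on the strands.} Assign independent vectors $a_{1},a_{2},a_{3}$, uniformly distributed in $[-1,1]^{m}$, to the strands through the corners of the root. Define $a_{s}$ on the other strands as follows. On the way from the root strand $i$ to the next root strand $j$, the vector increases by $t_{w}(a_{j}-a_{i})$ across the last edge of each path $w$, and does not change across the other exits. This is consistent, since $\sum t_{w}=1$.

Let $\Theta:(\RR/8\ZZ)^{m}\to[0,4]^{m}$ replace each coordinate by its distance to $8\ZZ$. This map is even and $1$-Lipschitz. Put
$$\eta_{s}=O\big(\Theta(U+a_{s})+b\zeta_{s}\big).$$
Here $U$ is uniform on the torus, $O$ is uniform in the orthogonal group, the $\zeta_{s}$ have a common smooth density supported in the unit ball and positive at $0$, and all these are independent of each other and of the $a_{i}$. The joint density of the $\eta_{s}$ is smooth, compactly supported and orthogonally invariant. So it defines a function $p$ on $TM^{\oplus k}$, where $k$ is the number of strands. The substitution $U\mapsto-U-a_{s}-a_{s'}$ shows that every pair $(\eta_{s},\eta_{s'})$ is exchangeable.

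For $U$ near $(2,\dots,2)$ we have $\Theta(U+a_{i})=U+a_{i}$. Therefore, for the marginal of $p$ in the three root strands, the right side of \eqref{limit} is positive whenever $|\xi_{2}|,|\xi_{3}|\le1$. Thus, for small $r$, the corresponding marginal of $p_{r}$ is at least $cr^{-2m}\one_{r}$.

\emph{Step 3: the system.} To each corner $i$ of $\cT$ attach a measure preserving bijection $\psi_{i}$ of $M$. At the corner of a strand nearest to the root, it is the parallel transport from the root. From there it is continued along the strand by the side maps. So $\psi_{i}$ differs from the parallel transport from the root by a bounded number of $O(\delta)$-shuffles, and at the root it is the identity.

For each vertex of $\cT$, take the marginal of \eqref{corrected} in the three strands passing through it, push it forward by the three maps $\psi_{i}$, and assign the result to the underlying vertex of $\cG$. Add these functions over all vertices of all the trees. At each vertex of $\cG$, the one-variable marginals of the sum are equal to a positive integer. Make these integers equal by adding nonnegative multiples of $T^{3}_{br}1$. We obtain a system $\mu$ of width at most $Cr$. Negative terms come only from the correction in \eqref{corrected}, so for small $\delta$
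\begin{equation}\label{lower}
\mu_{v}\geq r^{-2m}(c\one_{r}-C\one_{r/2}).
\end{equation}

\emph{Step 4: the defects.} By the choice of the maps $\psi_{i}$, the contributions of the two ends of an interior edge of a tree cancel exactly. So each defect is a sum of boundedly many terms, which come from the exits and from $T^{3}_{br}1$. They have the form $\pm q\circ(\beta\times\beta')$. Here $\beta,\beta'$ are products of boundedly many $O(\delta)$-shuffles, while $q$ does not depend on $\alpha$, is continuous and symmetric, has constant marginals, and is bounded by $Cr^{-m}$.

We claim that each $q$ has width at most $r/10$. Across the last edge of a path $w$ we have $|\eta_{s}-\eta_{s'}|\le2\sqrt m\,t_{w}+2b$. The exponential map is $2$-Lipschitz on small balls. The transport to either end of this edge has Lipschitz constant at most $L_{1}$, and also at most $L_{0}L(\phi_{w})\le L_{0}\sqrt\theta/t_{w}$. So the width is at most $(4L_{0}\sqrt{m\theta}+4bL_{1})r\le r/10$. For the other exits and for the terms involving $T^{k}_{br}$, it is at most $4bL_{1}r$.

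The sum of the functions $\pm q$ has zero marginals, as the defect does. By the two parts of Lemma \ref{filling}, for small $\delta$ each defect has a filling of width at most $r/2$, bounded by $Cr^{-2m}$. Subtracting these fillings preserves \eqref{lower} with a larger $C$, and it remains to divide by $cr^{-2m}$.
\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{main}
Let the fundamental group of a compact Riemann surface of genus greater than one act on a closed connected manifold by $C^{1}$ diffeomorphisms preserving a smooth positive measure. Suppose that \eqref{growth} holds, for instance that \eqref{kappa} holds. Then the action has a finite $\vep$-model for every $\vep>0$. The models can be chosen so that their distributions converge weakly to the normalized measure as $\vep\to0$.
\end{theorem}
\begin{proof}
For large $R$ let $k$ be the least integer with $2^{k}\geq C_{1}R$. Since $C_{2}^{k}$ grows polynomially in $R$, we can fix $R$ such that $C_{2}^{-k}\geq2C_{1}e^{-c_{1}R^{2}}$. Take $r$ so small that Proposition \ref{first} applies to $r$ and Proposition \ref{second} applies to $2r,4r,\dots,2^{k}r$. Then take $\delta\le r$ small enough for all these systems, and take $\alpha$ from Lemma \ref{lax}. The system
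$$\mu=2H+\sum_{j=1}^{k}C_{2}^{-j}G^{2^{j}r}$$
is balanced and has width at most $C_{2}2^{k}r$. The lower bounds for its terms telescope:
$$\mu_{v}\geq2\cdot\one_{r}-2C_{1}e^{-c_{1}R^{2}}\one_{2^{k}r}+C_{2}^{-k}\one_{2^{k}r}-\one_{r}\geq\one_{r}.$$
Now apply Proposition \ref{gluing} and let $r\to0$.
\end{proof}

\begin{remark}\label{point}
The images of these models become dense in $M$, so after a small change of one value of $f$ the image contains any prescribed point. By Lemma \ref{section}, if the action is smooth, every point of $\cM$ lies on an $\vep$-horizontal section over some connected finite unramified covering of $X$.
\end{remark}

\section{The critical exponent}\label{critical}
\subsection{Riemann bilinear relations}
Let $B$ be a quaternion division algebra over $\QQ$ that splits over $\RR$, and let $\mathcal{O}\subset B$ be an order. A torsion-free subgroup $\Ga$ of finite index in the group of units of $\mathcal{O}$ of norm one is a cocompact surface group in $\mathrm{SL}(2,\RR)$. It acts by left multiplication on $V=B\otimes\RR\simeq\RR^{2}\otimes\RR^{2}$, through the first factor. The invariant alternating forms on $V$ are $\omega=\det\otimes b$, where $b$ is a symmetric form on the second factor.

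For a subgroup $\Ga'\subset\Ga$ of finite index, the cup product and $\omega$ define a quadratic form $Q_{\omega}$ on $H^{1}(\Ga',V)$. By the Eichler-Shimura isomorphism \cite[Ch.~8]{Shi}, each class in $H^{1}(\Ga',\RR^{2})$ is represented by $\vartheta=\mathrm{Re}\big(f(z)\binom{z}{1}dz\big)$ for a unique holomorphic form $f$ of weight $3$, and
$$\det(\vartheta\wedge\vartheta)=2y\,|f(z)|^{2}\,dx\wedge dy.$$
So $Q_{\omega}$ is the tensor product of a definite form with $b$. It is definite if $b$ is definite, and it has nonzero isotropic vectors if $b$ is indefinite.

\subsection{An action without finite models}
The space of invariant forms is defined over $\QQ$. So we can choose invariant forms $\omega_{1},\omega_{2}$, integral on $\mathcal{O}$, such that $\omega_{\pm}=\omega_{1}\pm\sqrt2\,\omega_{2}$ correspond to a definite form $b_{+}$ and an indefinite form $b_{-}$. Let $N_{\pm}=V\times\RR$ be the Heisenberg groups with the law
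$$(v,t)(v',t')=(v+v',t+t'+\omega_{\pm}(v,v')).$$
The two real embeddings of $\QQ(\sqrt2)$ make $\Lambda=(\mathcal{O}\otimes\ZZ[\sqrt2])\times\ZZ[\sqrt2]$ a cocompact lattice in $N=N_{+}\times N_{-}$. The group $\Ga$ acts on $N$ by automorphisms preserving $\Lambda$.

A map $a=(u,t):\Ga'\to N_{\pm}$ is a crossed homomorphism, that is, $a(\g\g')=a(\g)\,\g(a(\g'))$, exactly when $u$ is a cocycle and
$$t(\g\g')-t(\g)-t(\g')=\omega_{\pm}(u(\g),\g u(\g')).$$
Thus a cocycle $u$ lifts to $N_{\pm}$ if and only if $Q_{\omega_{\pm}}[u]=0$. Choose a nonzero class $[u]\in H^{1}(\Ga,V)$ with $Q_{\omega_{-}}[u]=0$, and a lift $a:\Ga\to N_{-}\subset N$. The formula $\g\cdot x=a(\g)\g(x)$ defines a real-analytic volume preserving action on the $10$-dimensional nilmanifold $M=N/\Lambda$.

\begin{theorem}\label{sharp}
This action satisfies $L(\g)\le Ce^{\ell(\g)/2}$, and for small $\vep$ it has no finite $\vep$-model. In particular, Theorem \ref{main} fails for $\kappa=1/2$, and \eqref{growth} cannot be replaced by the divergence of $\sum L(\g)^{-2}$.
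\end{theorem}
\begin{proof}
For $z_{0}=\sqrt{-1}$ the norm of $\g$ on $\RR^{2}$ is $e^{\ell(\g)/2}$. Choose $1=\g_{0},\dots,\g_{k}=\g$ so that the points $\g_{j}z_{0}$ follow the geodesic from $z_{0}$ to $\g z_{0}$ in unit steps, up to a bounded error. Then $u(\g)=\sum_{j}\g_{j-1}u(\g_{j-1}^{-1}\g_{j})$, and so $|u(\g)|\le Ce^{\ell(\g)/2}$. In a right-invariant frame the derivative of the action of $\g$ is $(v,t)\mapsto(\g v,t)$ on the first factor, and
$$(v,t)\mapsto(\g v,\,t+2\omega_{-}(u(\g),\g v))=(\g v,\,t-2\omega_{-}(u(\g^{-1}),v))$$
on the second. This proves the estimate.

Suppose that there is an $\vep$-model. By Lemma \ref{section} we get a $C\vep$-horizontal section over a connected finite covering $Y=\Ga'\backslash\HH$. Its lift $F:\HH\to N$ satisfies
$$F(\g z)=a(\g)\,\g(F(z))\,\lambda(\g)^{-1},\quad\g\in\Ga',$$
where $\lambda:\Ga'\to\Lambda$ is a crossed homomorphism. Let $l$ be the underlying cocycle with values in $B\otimes\QQ(\sqrt2)$, and let $l_{\pm}$ be its images under the two real embeddings. Since $l_{+}$ lifts to $N_{+}$ and $Q_{\omega_{+}}$ is definite, $[l_{+}]=0$. Cohomology commutes with extension of the field of coefficients, so $[l]=0$, and hence $[l_{-}]=0$.

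Let $U:\HH\to V$ be the vector part of the $N_{-}$-component of $F$. Then $U(\g z)=\g U(z)+u(\g)-l_{-}(\g)$. So $dU$ is a closed $1$-form on $Y$, with values in the flat bundle $V$, that represents the pullback of $[u]$. Its pointwise norm, in a metric pulled back from $X$, is at most $C\vep$. By Poincar\'e duality there is a closed $V$-valued form $\vartheta$ on $X$ whose pairing with $[u]$ under $\omega_{+}$ equals $1$. Then
$$\deg(Y/X)=\int_{Y}\omega_{+}(dU\wedge\vartheta)\le C\vep\deg(Y/X),$$
with $C$ independent of $Y$. This is impossible for small $\vep$.
\end{proof}

A similar definiteness underlies Toledo's rigidity theorem \cite{Tol}.

\section{Stable vector bundles}\label{stable}
\subsection{The Ehrenpreis conjecture for bundles}
By the Narasimhan-Seshadri theorem, a stable bundle of rank $n$ and degree $0$ carries a flat unitary connection compatible with its holomorphic structure. Norms of forms below are taken in the hyperbolic metric.

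\begin{theorem}\label{bundles}
Let $\vep>0$.
\begin{itemize}
\item[(i)] For every stable bundle $E$ of degree $0$ on $X$ there are a finite unramified covering $Y\to X$ and a smooth unitary frame of the pullback of $E$ in which the Narasimhan-Seshadri connection is $d+A$ with $\sup_{Y}|A|\le\vep$. In particular, the pullback of $E$ is the deformation $\bar\partial+\mu$ of the trivial bundle, with $\sup_{Y}|\mu|\le\vep$.
\item[(ii)] Let $E_{1},E_{2}$ be stable bundles of degree $0$ and equal rank on any two compact Riemann surfaces of genus greater than one. Then the surfaces have finite unramified coverings, related by a $(1+\vep)$-quasiconformal homeomorphism, on which the pullbacks of $E_{1}$ and $E_{2}$ have frames as in \textup{(i)}.
\end{itemize}
\end{theorem}
\begin{proof}
The monodromy acts on $M=\mathrm{U}(n)$ by left translations, which are isometries, and $\cM$ is the bundle of unitary frames. So (i) follows from Theorem \ref{main} and Lemma \ref{section}. For (ii), take coverings related by a $(1+\vep)$-quasiconformal homeomorphism \cite{KM2}, and identify their fundamental groups by it. Apply (i) to both bundles and intersect the two subgroups of finite index. The estimates persist on further coverings.
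\end{proof}

For $n=1$, part (i) follows from the density of torsion points in the Jacobian. For $n>1$ this argument is not available, because by Jordan's theorem the representations with finite image are not dense in the character variety.

\subsection{Isomonodromy}
Let $Z\to X$ be a holomorphic family of compact Riemann surfaces of genus $h>1$, and let $\pi$ be the fundamental group of a fiber. For coprime $n\geq2$ and $d$ put
$$\cR=\Big\{(A_{i},B_{i})\in\mathrm{SU}(n)^{2h}:\prod_{i=1}^{h}[A_{i},B_{i}]=e^{2\pi\sqrt{-1}d/n}I\Big\},\qquad\cK=\cR/\mathrm{PU}(n).$$
Then $\cR\to\cK$ is a principal $\mathrm{PU}(n)$-bundle over a closed connected manifold. For each fiber, the Narasimhan-Seshadri theorem identifies $\cK$ with the moduli space of stable bundles of rank $n$ with a fixed determinant of degree $d$ \cite{NS,AB}.

A point of $\cR$ defines a homomorphism $\pi\to\mathrm{PU}(n)$. The action of an orientation preserving automorphism of $\pi$ on these homomorphisms lifts to $\cR$, uniquely up to $\mathrm{Hom}(\pi,\ZZ/n)$, and inner automorphisms have canonical lifts, given by conjugation. So an extension of the mapping class group by $\mathrm{Hom}(\pi,\ZZ/n)$ acts on $\cK$. Its pullback to $\Ga$ splits over a subgroup of finite index: first make the extension central, and then kill its class by a covering of degree $n$. We replace $X$ by the corresponding covering. Now $\Ga$ acts on $\cK$, and this action is covered by an action of $\pi_{1}(Z)$ on $\cR$ commuting with $\mathrm{PU}(n)$. The bundle $\cM=\Ga\backslash(\HH\times\cK)$ is the relative moduli space, and its horizontal foliation is the isomonodromy foliation. Fix a Riemannian metric on $Z$.

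\begin{theorem}\label{iso}
The action of $\Ga$ on $\cK$ has finite models equidistributed with respect to the symplectic volume of the Goldman form. For every $\vep>0$, every point of $\cM$ lies on an $\vep$-horizontal section over a finite unramified covering of $X$.

Consequently, for every stable bundle $E$ of rank $n$ and degree $d$ on a fiber of $Z$, there are a finite unramified covering $Y\to X$ and a $\mathrm{PU}(n)$-connection on $Z\times_{X}Y$ that is flat on all fibers, restricts on one fiber to the Narasimhan-Seshadri connection of $\mathbb{P}(E)$, and has curvature at most $\vep$ at every point in the pullback metric.
\end{theorem}
\begin{proof}
The action preserves the Goldman form \cite{Gol}, so we need to verify \eqref{kappa}. The tangent space of $\cK$ at $[\rho]$ is $H^{1}(\pi,\mathfrak{su}(n)_{\mathrm{Ad}\,\rho})$. Up to a constant factor, the Narasimhan-Atiyah-Bott norm of a class is the least $L^{2}$ norm of a closed form representing it. A $K$-quasiconformal map changes $L^{2}$ norms of $1$-forms by a factor of at most $\sqrt K$. Let $d_{T}=\frac12\log K$ be the Teichm\"uller distance, and let $\Phi:\HH\to T_{h}$ be the classifying map of the family. Using the metric of the fiber at $z_{0}$, we get
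$$L(\g)\le\exp d_{T}(\Phi(z_{0}),\Phi(\g z_{0})).$$

By Royden's theorem \cite{Roy} the Teichm\"uller metric is the Kobayashi metric, so $\|d\Phi\|\le1/2$ in our normalization. If equality holds at one point, then $\Phi$ is an isomorphism onto a Teichm\"uller disk \cite{EKK}, on which $\Ga$ acts cocompactly. This is impossible (cf.\ \cite{Vee}): the length of the shortest saddle connection is a positive continuous invariant function on the disk, and it tends to zero along a ray that contracts a saddle connection. Since $X$ is compact, $\kappa=\max\|d\Phi\|<1/2$. The first two assertions now follow from Theorem \ref{main} and Remark \ref{point}.

Let $\tilde Z$ be the universal covering of $Z$. The principal bundle
$$\pi_{1}(Z)\backslash(\tilde Z\times\cR)\longrightarrow\pi_{1}(Z)\backslash(\tilde Z\times\cK)=Z\times_{X}\cM$$
has a flat partial connection along the leaves $\tilde Z\times\{[\rho]\}$, with holonomy $\rho$ on the fibers of $Z$. Extend it to a connection. Its curvature is bounded and vanishes on the leaves. An $\vep$-horizontal section through the point corresponding to $E$ gives a map $Z\times_{X}Y\to Z\times_{X}\cM$ that sends each fiber into a leaf and whose differential is within $O(\vep)$ of being tangent to the leaves. The pullback connection has curvature $O(\vep)$, with a constant independent of $Y$, and has the required restrictions.
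\end{proof}

\begin{remark}
One cannot take $\vep=0$. Suppose that the monodromy has finite index in the mapping class group and that $h$ is large compared to $n$. Then, by the theorem of Landesman and Litt \cite{LL} applied to $\mathrm{Ad}\,\rho$, only representations with finite image lie on compact leaves.
\end{remark}

\subsection{Generalizations}
Let $G$ be a Lie group, $\Lambda\subset G$ a cocompact lattice with $G/\Lambda$ connected, and $\rho:\Ga\to G$ any homomorphism. For the action on $G/\Lambda$ we have $\|D\g\|=\|\mathrm{Ad}\,\rho(\g)\|$. Finite models through the base point correspond to Bowen's perturbations of $\rho$ that are virtually homomorphisms into $\Lambda$ \cite{Bow}. So Theorem \ref{main} answers his question positively under \eqref{growth}, with no assumption on the structure of $G$. Theorem \ref{sharp}, applied to the group $N\rtimes\Ga$ with the lattice $\Lambda\rtimes\Ga$, shows that the answer in general is negative.

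Condition \eqref{growth} is not necessary. The action on $\mathrm{PSL}(2,\RR)/\Lambda$ that corresponds to the classical Ehrenpreis conjecture has exponent $\kappa=1$, which is why \cite{KM2} is used in Theorem \ref{bundles}(ii). Finally, we have not proved Theorem \ref{iso} when the rank and the degree have a common factor. The moduli space is then singular in general, and this case would require a version of Theorem \ref{main} for stratified spaces.

\begin{thebibliography}{99}
\bibitem{AB} \textit{M.F. Atiyah} and \textit{R. Bott}, The Yang-Mills equations over Riemann surfaces, Phil. Trans. R. Soc. London \textbf{A308} (1983), 523--615.
\bibitem{BJ} \textit{C.J. Bishop} and \textit{P.W. Jones}, Hausdorff dimension and Kleinian groups, Acta Math. \textbf{179} (1997), 1--39.
\bibitem{Bow} \textit{L. Bowen}, Free groups in lattices, Geom. Topol. \textbf{13} (2009), 3021--3054.
\bibitem{BT} \textit{L. Bowen} and \textit{R. Tucker-Drob}, On a co-induction question of Kechris, Israel J. Math. \textbf{194} (2013), 209--224.
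\bibitem{Cal} \textit{D. Calegari}, Stable commutator length is rational in free groups, J. Amer. Math. Soc. \textbf{22} (2009), 941--961.
\bibitem{EKK} \textit{C.J. Earle}, \textit{I. Kra} and \textit{S.L. Krushkal'}, Holomorphic motions and Teichm\"uller spaces, Trans. Amer. Math. Soc. \textbf{343} (1994), 927--948.
\bibitem{Gol} \textit{W.M. Goldman}, The symplectic nature of fundamental groups of surfaces, Advances in Math. \textbf{54} (1984), 200--225.
\bibitem{KLM} \textit{J. Kahn}, \textit{F. Labourie} and \textit{S. Mozes}, Surface groups in uniform lattices of some semi-simple groups, arXiv:1805.10189.
\bibitem{KM1} \textit{J. Kahn} and \textit{V. Markovi\'c}, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, Ann. of Math. \textbf{175} (2012), 1127--1190.
\bibitem{KM2} \textit{J. Kahn} and \textit{V. Markovi\'c}, The good pants homology and the Ehrenpreis conjecture, Ann. of Math. \textbf{182} (2015), 1--72.
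\bibitem{KN} \textit{D. Kerr} and \textit{P.W. Nowak}, Residually finite actions and crossed products, Ergodic Theory Dynam. Systems \textbf{32} (2012), 1585--1614.
\bibitem{LL} \textit{A. Landesman} and \textit{D. Litt}, Canonical representations of surface groups, arXiv:2205.15352.
\bibitem{Lax} \textit{P.D. Lax}, Approximation of measure preserving transformations, Comm. Pure Appl. Math. \textbf{24} (1971), 133--135.
\bibitem{LS} \textit{A. Lubotzky} and \textit{Y. Shalom}, Finite representations in the unitary dual and Ramanujan groups, Contemp. Math. \textbf{347} (2004), 173--189.
\bibitem{Ly} \textit{R. Lyons}, Random walks and percolation on trees, Ann. Probab. \textbf{18} (1990), 931--958.
\bibitem{NS} \textit{M.S. Narasimhan} and \textit{C.S. Seshadri}, Stable and unitary vector bundles on a compact Riemann surface, Ann. of Math. \textbf{82} (1965), 540--567.
\bibitem{Rao} \textit{Z. Rao}, Subgroups of genus-2 quasi-Fuchsian groups and cocompact Kleinian groups, arXiv:2302.01995.
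\bibitem{RRS} \textit{V. R\"odl}, \textit{A. Ruci\'nski} and \textit{E. Szemer\'edi}, A Dirac-type theorem for 3-uniform hypergraphs, Combin. Probab. Comput. \textbf{15} (2006), 229--251.
\bibitem{Roy} \textit{H.L. Royden}, Automorphisms and isometries of Teichm\"uller space, Ann. of Math. Studies \textbf{66} (1971), 369--383.
\bibitem{Shi} \textit{G. Shimura}, Introduction to the Arithmetic Theory of Automorphic Functions, Princeton University Press, 1971.
\bibitem{Tak} \textit{L.A. Takhtajan}, Goldman form, flat connections and stable vector bundles, arXiv preprint, May 2021.
\bibitem{Tol} \textit{D. Toledo}, Representations of surface groups in complex hyperbolic space, J. Differential Geom. \textbf{29} (1989), 125--133.
\bibitem{Vee} \textit{W.A. Veech}, Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards, Invent. Math. \textbf{97} (1989), 553--583.
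\end{thebibliography}
\end{document}
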